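\documentclass{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumerate}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\hyp}{\mathbb H}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Largest hyperbolic actions of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A largest hyperbolic action of a group is a cobounded action on a hyperbolic space which dominates all other such actions. Abbott and Rasmussen showed that several families of non-hyperbolic groups do not have one. We prove that a countable acylindrically hyperbolic group has a largest hyperbolic action if and only if it is hyperbolic. The proof shows that every such group acts properly on a product of two hyperbolic spaces, with a cobounded quasi-parabolic action on each factor. We also determine exactly which compact orientable 3--manifold groups have a largest hyperbolic action, answering a question of Abbott, Nguyen, and Rasmussen. Examples show that countability cannot be dropped and that acylindricity cannot be weakened to the existence of a WWPD element.
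\end{abstract}

\section{Introduction}

A group typically acts on many Gromov hyperbolic spaces, and each action displays only part of its geometry. Abbott, Balasubramanya, and Osin \cite{abo} organized the cobounded hyperbolic actions of a group $G$ into a poset $\HH(G)$, whose elements are called \emph{hyperbolic structures} (see Section \ref{sec:structures}). One action dominates another if there is a coarsely equivariant, coarsely Lipschitz map from the first space to the second. An action which dominates all the others is a \emph{largest hyperbolic action}. Every hyperbolic group has one, namely its action on a locally finite Cayley graph.

Abbott and Rasmussen suggested that few other groups do. In \cite[Theorem~1.1]{ar} they ruled out a largest action for most mapping class groups, non-free right-angled Artin groups, Baumslag--Solitar groups, three families of 3--manifold groups, and finitely generated solvable groups with first Betti number at least two. With Nguyen \cite{anr}, they went on to treat many non-geometric 3--manifolds, as well as a finite cover of every non-geometric 3--manifold. These arguments handle one family at a time, and most of them rely on a pair of commuting elements which are loxodromic in different actions.

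Many of these groups are acylindrically hyperbolic. Our main theorem settles the problem for all countable groups in that class.

\begin{thm}\label{thm:main}
The following are equivalent for a countable acylindrically hyperbolic group $G$:
\begin{enumerate}[(1)]
\item $\HH(G)$ has a largest element;
\item any two quasi-parabolic structures on $G$ have a common upper bound in $\HH(G)$;
\item $G$ is hyperbolic.
\end{enumerate}
\end{thm}

We deduce this from a structural result. Call a finite family of hyperbolic structures \emph{proper} if every subset of $G$ which is bounded in all of them is finite. Equivalently, the diagonal action on the product of the corresponding spaces is metrically proper. We write $\LL_q$ for the lineal structure defined by a nonzero homogeneous quasimorphism $q$.

\begin{thm}\label{thm:proper}
Let $G$ be a countable group, let $[T]\in\HH(G)$ be acylindrical and of general type, and let $q$ be a nonzero homogeneous quasimorphism which is bounded on $T$. Then there are quasi-parabolic structures $[S_+]$ and $[S_-]$ dominating $\LL_q$ such that any two of $[S_+]$, $[S_-]$, $[T]$ form a proper family. See Figure \ref{fig:poset}.

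In particular, every countable acylindrically hyperbolic group acts metrically properly on a product of two hyperbolic graphs, with a cobounded quasi-parabolic action on each factor.
\end{thm}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.5]
\node[circle, draw, minimum size=1.1cm] (p) at (-4,3) {$[S_+]$};
\node[circle, draw, minimum size=1.1cm] (t) at (0,3) {$[T]$};
\node[circle, draw, minimum size=1.1cm] (m) at (4,3) {$[S_-]$};
\node[circle, draw, minimum size=1.1cm] (l) at (0,0) {$\LL_q$};
\node[circle, draw, minimum size=1.1cm] (e) at (0,-3) {$*$};
\draw[thick] (e) -- (l) -- (t);
\draw[thick] (p) -- (l) -- (m);
\end{tikzpicture}
\caption{The structures in Theorem \ref{thm:proper}. If $G$ is not hyperbolic, no two structures in the top row have a common upper bound.}
\label{fig:poset}
\end{figure}

A proper pair of quasi-parabolic structures lying over a lineal one is familiar from the amenable setting. It occurs for Anosov mapping torus groups \cite[Theorem~1.3]{ar} and, more generally, for groups acting geometrically on horocyclic products without exchanging the factors \cite{caplinger}. Theorem \ref{thm:proper} finds the same configuration in mapping class groups and in $\Out(F_n)$. The condition that $q$ is bounded on $T$ cannot be removed, since mapping class groups have maximal lineal structures defined by quasimorphisms \cite[Theorem~1.2]{ar}.

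Proper actions on finite products of hyperbolic spaces, possibly permuting the factors, were constructed for mapping class groups by Bestvina, Bromberg, and Fujiwara \cite{bbf} and were studied further by Tao and Wan \cite{tw}. In the language of \cite{tw}, Theorem \ref{thm:proper} says that every countable acylindrically hyperbolic group has property PH$_0$, and that two factors suffice.

Here are some of the groups to which these results apply.

\begin{cor}\label{cor:list}
A group of any of the following kinds has a largest hyperbolic action if and only if it is hyperbolic:
\begin{itemize}
\item $\Out(F_n)$,
\item a subgroup of a finite-type mapping class group which contains a pseudo-Anosov element,
\item a countable group which is hyperbolic relative to proper subgroups,
\item a finitely generated one-relator group with at least three generators,
\item a group acting properly on a proper CAT(0) space with a rank one element,
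\item a subdirect product of finitely many countable groups, each acylindrically hyperbolic or virtually cyclic (for instance a right-angled Artin group or a braid group),
\item a generalized Baumslag--Solitar group.
\end{itemize}
\end{cor}

For 3--manifolds we obtain a complete classification. Capping off boundary spheres does not change the fundamental group, so we assume there are none.

\begin{thm}\label{thm:3mfld}
Let $M$ be a compact, connected, orientable 3--manifold with no spherical boundary components. Then $\HH(\pi_1(M))$ has a largest element if and only if one of the following holds:
\begin{enumerate}[(1)]
\item $\pi_1(M)$ is hyperbolic;
\item $M$ is a closed Seifert manifold with base orbifold $S^2(3,3,3)$, $S^2(2,4,4)$, or $S^2(2,3,6)$;
\item $M$ is a closed Sol manifold with $b_1(M)=0$.
\end{enumerate}
In cases (2) and (3), the poset has at most two elements.
\end{thm}

Thus no irreducible non-geometric 3--manifold with empty or toroidal boundary has a fundamental group with a largest hyperbolic action. This answers the question in the introduction of \cite{anr} about graph manifolds whose underlying graph has one vertex. Corollary \ref{cor:list} and Theorem \ref{thm:3mfld} contain every case of \cite[Theorem~1.1]{ar} except the last, on general solvable groups, which we do not treat.

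Finally, we show that Theorem \ref{thm:main} is sharp in three respects.

\begin{thm}\label{thm:sharp}
There exist non-hyperbolic groups of each of the following kinds:
\begin{enumerate}[(1)]
\item an uncountable acylindrically hyperbolic group with a largest hyperbolic action;
\item a finitely presented group with a largest hyperbolic action which is faithful, is of general type, and has a WWPD element;
\item a finitely presented acylindrically hyperbolic group with a hyperbolic structure dominating every structure that is not quasi-parabolic.
\end{enumerate}
\end{thm}

\subsection{About the proofs}

Our quasi-parabolic actions come from functions of the following type.

\begin{defn}\label{def:height}
Let $q\colon G\to\R$ be a nonzero homogeneous quasimorphism. A \emph{height function over $q$} is a symmetric function $h\colon G\times G\to\R$ for which there is a constant $K$ such that, for all $g,x,y,z\in G$,
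\begin{itemize}
\item[(H1)] $h(x,y)\geq q(x)$;
\item[(H2)] $|h(gx,gy)-h(x,y)-q(g)|\leq K$; and
\item[(H3)] $h(x,z)\leq\max\{h(x,y),h(y,z)\}+K$.
\end{itemize}
\end{defn}

The model is the upper half-plane. There $q(x)$ is the logarithm of the imaginary part of $x$, and $h(x,y)$ is the largest value of $q$ on the geodesic from $x$ to $y$. Our main lemma recovers a hyperbolic space from this data.

\begin{lem}\label{lem:main}
Let $h$ be a height function over $q$. Then there is a structure $[S]\in\HH(G)$ such that $G$ fixes a point of $\partial\Gamma(G,S)$, and such that $q$ and $h(1,\cdot)$ are bounded on every subset of $G$ which is bounded in $\Gamma(G,S)$.
\end{lem}

The construction is a coarsely equivariant version of the hyperbolic cone over a metric space (see \cite{bs}). It plays the role that the confining subsets of Caprace, Cornulier, Monod, and Tessera \cite{ccmt} play when $q$ is a homomorphism to $\Z$.

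To prove Theorem \ref{thm:proper} we build two height functions from the graph $\Gamma(G,T)$. The first is the logarithm of the length of a geodesic weighted by $e^q$, in the spirit of the conformal deformations of \cite{bhk}. Using it for both $q$ and $-q$ controls distances in $\Gamma(G,T)$. The second must tell apart the infinitely many elements in a ball of $\Gamma(G,T)$. For this we exhaust $G$ by finite sets, and we measure a piece of a geodesic by the first set in which an element with such a piece appears. Acylindricity says that two given geodesics can be made to overlap along a long segment in only finitely many ways. If the exhaustion grows fast enough, this yields (H3).

\subsection{Organization}

Section \ref{sec:background} collects the background we need, and Section \ref{sec:mainlem} contains the proof of Lemma \ref{lem:main}. Theorems \ref{thm:main} and \ref{thm:proper} are proved in Section \ref{sec:ah}. We prove Corollary \ref{cor:list} in Section \ref{sec:extensions} and Theorem \ref{thm:3mfld} in Section \ref{sec:3mfld}. The examples for Theorem \ref{thm:sharp} are in Section \ref{sec:examples}, which depends only on Section \ref{sec:background}.

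\section{Background}\label{sec:background}

\subsection{Actions on hyperbolic spaces}\label{sec:actions}

The Gromov product in a metric space is $(x|y)_p=\frac12\big(d(p,x)+d(p,y)-d(x,y)\big)$. If $X$ is a hyperbolic graph, then there is an integer $\delta\geq1$ such that the following hold for all vertices $p,x,y,z$.
\begin{itemize}
\item[(G1)] $(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta$.
\item[(G2)] In a geodesic triangle with corners $x,y,z$, each vertex of one side is within $\delta$ of a vertex of one of the other two sides.
\item[(G3)] Every geodesic from $x$ to $y$ has a vertex within $(x|y)_p+\delta$ of $p$.
\end{itemize}
We will use the following estimate to change the basepoint of a Gromov product.

\begin{lem}\label{lem:basepoint}
If $a,b,m,p$ are vertices with $(a|b)_p\leq d(p,m)-\delta\leq (b|m)_p$, then $(a|b)_m\leq2\delta$.
\end{lem}

\begin{proof}
By (G1), $(a|m)_p\geq(a|b)_p-\delta$. Expanding the Gromov products gives
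\[(a|b)_m=\big(d(p,m)-(b|m)_p\big)+\big((a|b)_p-(a|m)_p\big)\leq2\delta.\qedhere\]
\end{proof}

To show that a graph is hyperbolic we use Bowditch's form of a criterion of Masur and Schleimer.

\begin{prop}[{\cite[Proposition~3.1]{bowditch}}]\label{prop:guess}
Let $\Gamma$ be a connected graph, and for each pair of vertices $x,y$ let $P(x,y)$ be a connected subgraph containing $x$ and $y$. Suppose there is a constant $C$ such that, for all vertices $x,y,z$,
\begin{itemize}
\item $P(x,z)$ lies in the $C$--neighborhood of $P(x,y)\cup P(y,z)$, and
\item $P(x,y)$ has diameter at most $C$ if $d(x,y)\leq1$.
\end{itemize}
Then $\Gamma$ is hyperbolic.
\end{prop}

All actions on metric spaces are isometric. An action on a hyperbolic space is \emph{elliptic}, \emph{parabolic}, or \emph{lineal} if its limit set has zero, one, or two points, respectively. Otherwise it is \emph{quasi-parabolic} if it fixes a boundary point and of \emph{general type} if it does not. The elliptic actions are those with bounded orbits. A parabolic action fixes exactly one boundary point and is never cobounded. An action has a loxodromic element exactly when it is neither elliptic nor parabolic. A group with a quasi-parabolic action contains a free subsemigroup of rank two, and a group with a general type action contains a free subgroup of rank two. See \cite[Section~3]{ccmt}.

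An affine map $x\mapsto\lambda x+c$ of $\R$ extends to the isometry $(x,y)\mapsto(\lambda x+c,|\lambda|y)$ of the upper half-plane $\hyp^2$. A set of such maps moves a basepoint a bounded amount exactly when $c$ and $\log|\lambda|$ are bounded on it. A group of such maps acts coboundedly on $\hyp^2$ if it contains a nontrivial translation and a map with $|\lambda|\neq1$.

\subsection{Hyperbolic structures}\label{sec:structures}

For a possibly infinite generating set $S$ of $G$, let $\Gamma(G,S)$ be the Cayley graph, $d_S$ its metric, and $\|g\|_S=d_S(1,g)$. Following \cite{abo}, we say that $S$ \emph{dominates} a generating set $T$ if $S$ is bounded in $\Gamma(G,T)$. Two generating sets are \emph{equivalent} if each dominates the other, that is, if their Cayley graphs have the same bounded sets of vertices. The poset $\HH(G)$ consists of the equivalence classes $[S]$ with $\Gamma(G,S)$ hyperbolic, ordered by domination.

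By the Schwarz--Milnor lemma \cite[Lemma~3.11]{abo}, a cobounded action on a geodesic hyperbolic space determines an element of $\HH(G)$. A subset of $G$ is bounded in this structure exactly when it moves a basepoint a bounded amount. There is a unique elliptic structure, and it is the smallest element of $\HH(G)$. Distinct lineal structures are incomparable \cite[Theorem~2.3]{abo}.

Proper families are relevant for the following reason.

\begin{lem}\label{lem:upper}
If a proper family in $\HH(G)$ has an upper bound, then $G$ is hyperbolic. Consequently, a group with a proper family has a largest hyperbolic action if and only if it is hyperbolic.
\end{lem}

\begin{proof}
If $[S]$ is an upper bound, then $S$ is bounded in each member of the family and so is finite. Since $\Gamma(G,S)$ is hyperbolic, so is $G$. Conversely, a finite generating set dominates every generating set.
\end{proof}

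\subsection{Quasimorphisms}\label{sec:qm}

A function $q\colon G\to\R$ is a \emph{quasimorphism} if its \emph{defect} $D(q)=\sup_{x,y}|q(xy)-q(x)-q(y)|$ is finite. It is \emph{homogeneous} if $q(g^n)=nq(g)$ for all $g\in G$ and $n\in\Z$. Each quasimorphism differs by a bounded function from a homogeneous one. Homogeneous quasimorphisms are conjugation invariant, and on amenable groups they are homomorphisms.

Let $q$ be a nonzero homogeneous quasimorphism. For large $C$, the set $S=\{g:|q(g)|<C\}$ generates $G$, and $q\colon(G,d_S)\to\R$ is a quasi-isometry \cite[Lemma~4.15]{abo}. This defines the lineal structure $\LL_q=\LL_{-q}$, whose bounded sets are the sets on which $q$ is bounded.

An action fixing a boundary point has a \emph{Busemann quasimorphism}, which is homogeneous and is nonzero precisely on the loxodromic elements. For a cobounded lineal action fixing both boundary points, the two Busemann quasimorphisms have the form $\pm\beta$, and the structure is $\LL_\beta$. See \cite[Section~3]{ccmt} and \cite[Section~4]{abo}.

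\subsection{Acylindrical actions}

An action of $G$ on $X$ is \emph{acylindrical} if for every $\varepsilon>0$ there are $\rho(\varepsilon),N(\varepsilon)>0$ such that, whenever $d(x,y)\geq\rho(\varepsilon)$, at most $N(\varepsilon)$ elements of $G$ move both $x$ and $y$ by at most $\varepsilon$. The group $G$ is \emph{acylindrically hyperbolic} if there is $[T]\in\HH(G)$ for which the action on $\Gamma(G,T)$ is acylindrical and of general type \cite[Theorem~1.2]{osin}.

The quasimorphisms needed in Theorem \ref{thm:proper} are provided by Bestvina and Fujiwara.

\begin{prop}[\cite{bf}]\label{prop:bf}
If $[T]\in\HH(G)$ is acylindrical and of general type, then some nonzero homogeneous quasimorphism on $G$ is bounded on $T$.
\end{prop}

Indeed, the action on $\Gamma(G,T)$ satisfies the WPD condition. By \cite[Proposition~6]{bf} and the proof of \cite[Theorem~1]{bf}, there is an unbounded quasimorphism of the form $g\mapsto c_{w,W}(1,g)-c_{w^{-1},W}(1,g)$. The counting functions which appear here take values in $[0,\|g\|_T]$ by their definition. Hence this quasimorphism and its homogenization are bounded on $T$.

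\section{Main lemma}\label{sec:mainlem}

The proof of Lemma \ref{lem:main} imitates the upper half-plane. To travel from $x$ to $y$, we go up from $x$ to height $h(x,y)$, take one step sideways, and come down to $y$.

\begin{proof}[Proof of Lemma \ref{lem:main}]
Increase the constant $K$ of Definition \ref{def:height} so that $K\geq\max\{D(q),1\}$. Since $q$ is nonzero and homogeneous, there is $t\in G$ with $\tau:=q(t)\geq2K$. For every $x\in G$,
\begin{equation}\label{eq:step}
K\leq q(xt)-q(x)\leq2\tau.
\end{equation}
Let $A=\max\{h(1,1),h(1,t)\}+K$, which is positive by (H1). By (H2), both $h(x,x)$ and $h(x,xt)$ are at most $q(x)+A$. It follows that
\begin{equation}\label{eq:ray}
h(x,xt^n)\leq q(xt^n)+A\qquad\text{for all }n\geq0.
\end{equation}
Indeed, if this holds for $n$, then (H3) and \eqref{eq:step} give
\[h(x,xt^{n+1})\leq\max\{h(x,xt^n),h(xt^n,xt^{n+1})\}+K\leq q(xt^n)+A+K\leq q(xt^{n+1})+A.\]

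Set $R=A+2\tau+3K$ and
\[S=\{g\in G: h(1,g)\leq R\text{ and }h(1,g^{-1})\leq R\}.\]
Property (H2) and the symmetry of $h$ give the two implications
\begin{align}
h(x,y)\leq\min\{q(x),q(y)\}+R-K\quad&\Longrightarrow\quad x^{-1}y\in S,\label{eq:in}\\
x^{-1}y\in S\quad&\Longrightarrow\quad h(x,y)\leq\min\{q(x),q(y)\}+R+K.\label{eq:out}
\end{align}
In particular, $1$ and $t$ lie in $S$.

For $x\in G$ and $s\in\R$, let $x[s]$ be the first term of the sequence $x,xt,xt^2,\ldots$ at which $q$ is at least $s$. By \eqref{eq:step}, we have:
\begin{enumerate}[(a)]
\item if $s\leq q(x)$ then $x[s]=x$, and if $s\geq q(x)$ then $s\leq q(x[s])\leq s+2\tau$;
\item $x[s]$ is either $x[s-K]$ or $x[s-K]t$.
\end{enumerate}
We claim that also
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item if $s\geq h(x,y)$, then $x[s]^{-1}y[s]\in S$.
\end{enumerate}
For such $s$ we have $s\geq q(x)$ and $s\geq q(y)$ by (H1). Applying (H3) twice, and then \eqref{eq:ray} and (a), we obtain
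\[h(x[s],y[s])\leq\max\{h(x[s],x),h(x,y),h(y,y[s])\}+2K\leq s+2\tau+A+2K=s+R-K.\]
Since $q(x[s])$ and $q(y[s])$ are at least $s$, statement (c) follows from \eqref{eq:in}.

By (a)--(c), the set $S$ generates $G$, and the subgraph $P(x,y)$ of $\Gamma(G,S)$ spanned by
\[\{x[s]:s\leq h(x,y)\}\cup\{y[s]:s\leq h(x,y)\}\]
is connected and contains $x$ and $y$. We check the hypotheses of Proposition \ref{prop:guess}.

Consider a vertex of $P(x,z)$. By symmetry, we may take it to be $x[s]$ with $s\leq h(x,z)$. Put $s'=s-K$. Then $d_S(x[s],x[s'])\leq1$ by (b), and $s'\leq\max\{h(x,y),h(y,z)\}$ by (H3). If $s'\leq h(x,y)$, then $x[s']\in P(x,y)$. Otherwise $h(x,y)<s'\leq h(y,z)$, so $y[s']\in P(y,z)$, and $d_S(x[s'],y[s'])\leq1$ by (c). In both cases $x[s]$ is within distance $2$ of $P(x,y)\cup P(y,z)$.

Next suppose $d_S(x,y)\leq1$. By \eqref{eq:out}, $h(x,y)\leq q(x)+R+K$. So (a) and (b) show that $d_S(x,x[s])\leq R/K+2$ whenever $s\leq h(x,y)$. The same holds for $y$, which bounds the diameter of $P(x,y)$. Hence $\Gamma(G,S)$ is hyperbolic.

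By (H1) and \eqref{eq:out}, $q$ changes by at most $R+K$ along an edge of $\Gamma(G,S)$. If $1=x_0,\ldots,x_n=g$ is an edge path with $n\geq1$, it follows that $|q(x_i)|\leq i(R+K)$, and then $h(x_{i-1},x_i)\leq i(R+K)$ by \eqref{eq:out}. Repeated use of (H3) gives $0\leq h(1,g)\leq n(R+2K)$. Thus $q$ and $h(1,\cdot)$ are bounded on bounded sets.

Finally, $t$ is loxodromic on $\Gamma(G,S)$, because $q$ is Lipschitz and $q(t^n)=n\tau$. For each $g\in G$, statement (c) gives $d_S(1[s],g[s])\leq1$ for all large $s$. So the quasi-geodesic rays $(t^n)_{n\geq0}$ and $(gt^n)_{n\geq0}$ have the same endpoint, and $G$ fixes the attracting point of $t$.
\end{proof}

\section{Acylindrically hyperbolic groups}\label{sec:ah}

Throughout this section, $G$, $T$, and $q$ are as in Theorem \ref{thm:proper}. Distances, geodesics, and Gromov products are taken in $X=\Gamma(G,T)$. We write $d=d_T$ and $\|g\|=\|g\|_T$, and we fix an integer $\delta\geq1$ satisfying (G1)--(G3).

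Along an edge of $X$, the function $q$ changes by at most $\sup_T|q|+D(q)$. Multiplying $q$ by a positive constant does not change $\LL_q$, so we assume that
\begin{equation}\label{eq:lip}
|q(x)-q(y)|\leq d(x,y)\qquad\text{for all }x,y\in G.
\end{equation}

\subsection{Largest actions}

The two height functions are given by the following lemmas, both of which apply equally to $-q$.

\begin{lem}\label{lem:h1}
The formula
\[h_1(x,y)=\log\ \sup_\gamma\ \sum_{p\in\gamma}e^{q(p)}\]
defines a height function over $q$. Here $\gamma$ ranges over the geodesics from $x$ to $y$, and $p$ over the vertices of $\gamma$.
\end{lem}

\begin{lem}\label{lem:h2}
There is a height function $h_2$ over $q$ such that the set $\{g\in G:\|g\|\leq C,\ h_2(1,g)\leq C\}$ is finite for every $C$.
\end{lem}

We first derive the two main theorems from these statements.

\begin{proof}[Proof of Theorem \ref{thm:proper} using Lemmas \ref{lem:h1} and \ref{lem:h2}]
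The maximum of two height functions over $q$ is again one. Let $h_+=\max\{h_1,h_2\}$, and let $h_-$ be the height function over $-q$ obtained in the same way. Lemma \ref{lem:main} produces structures $[S_+]$ and $[S_-]$ from $h_+$ and $h_-$. They dominate $\LL_q$, because $q$ is bounded on $S_+$ and on $S_-$.

Suppose that $B\subseteq G$ is bounded in $[T]$ and in $[S_+]$. Then $\|\cdot\|$ and $h_2(1,\cdot)$ are bounded on $B$, so $B$ is finite by Lemma \ref{lem:h2}. The same holds for $[T]$ and $[S_-]$. For any geodesic $\gamma$ from $1$ to $g$, we have
\[e^{h_+(1,g)}+e^{h_-(1,g)}\geq\sum_{p\in\gamma}\big(e^{q(p)}+e^{-q(p)}\big)\geq2\|g\|.\]
Hence a set which is bounded in $[S_+]$ and in $[S_-]$ is also bounded in $[T]$, and so it too is finite.

We now show that $[S_+]$ is quasi-parabolic; the argument for $[S_-]$ is the same. Choose $t\in G$ with $q(t)>0$. By \eqref{eq:lip}, $t$ is loxodromic on $X$. The action on $X$ is of general type, so some $a\in G$ moves the repelling point of $t$. For $g_n=t^nat^{-n}$ with $n\geq0$, the Gromov products
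\[(1|g_n)_{t^n}=(t^{-n}|at^{-n})_1\]
are therefore bounded by a constant $C$. By (G3) and \eqref{eq:lip}, $h_1(1,g_n)\geq nq(t)-C-\delta$, so the set $\{g_n\}$ is unbounded in $[S_+]$. It is bounded in $\LL_q$, since $q(g_n)=q(a)$. Thus $[S_+]$ strictly dominates a lineal structure, and so it is neither elliptic nor lineal. As $G$ fixes a boundary point, $[S_+]$ is quasi-parabolic.

The last assertion of the theorem follows, because a suitable $q$ exists by Proposition \ref{prop:bf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implications (3)$\Rightarrow$(1)$\Rightarrow$(2) are immediate. If (2) holds, then the proper family $\{[S_+],[S_-]\}$ of Theorem \ref{thm:proper} has an upper bound, and $G$ is hyperbolic by Lemma \ref{lem:upper}.
\end{proof}

\subsection{Weighted lengths of geodesics}

\begin{proof}[Proof of Lemma \ref{lem:h1}]
A geodesic from $x$ to $y$ has $d(x,y)+1$ vertices, and $q\leq q(x)+d(x,y)$ at each of them. So $h_1$ is finite. It is symmetric, it satisfies (H1) because $x\in\gamma$, and it satisfies (H2) with constant $D(q)$.

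For (H3), let $\gamma$, $\gamma'$, $\gamma''$ be geodesics from $x$ to $z$, from $x$ to $y$, and from $y$ to $z$. By (G2), we may assign to each vertex $p\in\gamma$ a vertex $p'\in\gamma'\cup\gamma''$ with $d(p,p')\leq\delta$. Then $q(p)\leq q(p')+\delta$. Since $\gamma$ is a geodesic, each $p'$ is assigned to at most $2\delta+1$ vertices $p$. Therefore
\[\sum_{p\in\gamma}e^{q(p)}\leq(2\delta+1)e^\delta\big(e^{h_1(x,y)}+e^{h_1(y,z)}\big),\]
and (H3) holds with constant $\delta+\log(4\delta+2)$.
\end{proof}

\subsection{Complexity of geodesics}

It remains to prove Lemma \ref{lem:h2}. Fix an integer $L\geq\rho(12\delta)+6\delta$, where $\rho$ is the function in the definition of acylindricity.

\begin{defn}
Let $u,v,u',v'\in G$. The pair $(u,v)$ is \emph{linked} to the pair $(u',v')$ if either $v=u'$, or there are $m_1,m_2\in G$ with $d(m_1,m_2)\geq L$ and
\[(u|v)_{m_i}\leq2\delta,\qquad(u'|v')_{m_i}\leq2\delta\qquad\text{for }i=1,2.\]
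\end{defn}

The second alternative says that the geodesics joining the two pairs travel together for a distance of about $L$. Linking is invariant under left translation. Apart from the existence of $q$, the next lemma is the only place where acylindricity is used, and it is the only place where countability is used.

\begin{lem}\label{lem:kappa}
There is a function $\kappa\colon G\to\Z_{\geq0}$ with finite sublevel sets such that $\kappa(g^{-1})=\kappa(g)$ for all $g$, and
\[\kappa(u^{-1}v')\leq\max\{\kappa(u^{-1}v),\kappa(u'^{-1}v')\}+1\]
whenever $(u,v)$ is linked to $(u',v')$.
\end{lem}

\begin{proof}
For $f,f'\in G$, let $E(f,f')$ be the set of $g\in G$ such that $(1,f)$ is linked to $(g,gf')$. We claim that this set is finite. Fix geodesics $\gamma$ from $1$ to $f$ and $\gamma'$ from $1$ to $f'$. Let $g\in E(f,f')$ with $g\neq f$, and let $m_1,m_2$ be as in the definition. By (G3), each $m_i$ is within $3\delta$ of a vertex of $\gamma$ and of a vertex of $g\gamma'$. So there are vertices $p_1,p_2\in\gamma$ and $p_1',p_2'\in\gamma'$ with
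\[d(p_1,p_2)\geq L-6\delta\geq\rho(12\delta)\qquad\text{and}\qquad d(p_i,gp_i')\leq6\delta\quad\text{for }i=1,2.\]
There are finitely many possible quadruples $(p_1,p_2,p_1',p_2')$. If $g$ and $g_0$ give the same quadruple, then
\[d(gg_0^{-1}p_i,p_i)=d(g_0^{-1}p_i,g^{-1}p_i)\leq d(g_0^{-1}p_i,p_i')+d(p_i',g^{-1}p_i)\leq12\delta\]
for $i=1,2$. By acylindricity, each quadruple arises from at most $N(12\delta)$ elements $g$. This proves the claim.

Enumerate $G=\{g_1,g_2,\ldots\}$ and put $F_0=\{1\}$. Given a finite set $F_k$, let $F_{k+1}$ consist of the elements of the finite set
\[F_k\cup\{g_{k+1}\}\cup\bigcup_{f,f'\in F_k}E(f,f')f'\]
and their inverses. Define $\kappa(g)=\min\{k:g\in F_k\}$. Suppose that $(u,v)$ is linked to $(u',v')$ and that $f=u^{-1}v$ and $f'=u'^{-1}v'$ lie in $F_k$. Then $u^{-1}u'\in E(f,f')$, and so $u^{-1}v'=(u^{-1}u')f'\in F_{k+1}$.
\end{proof}

We now localize $\kappa$. Set
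\[\langle x|y\rangle_p=\begin{cases}(x|y)_p&\text{if }x\neq y,\\ \infty&\text{if }x=y.\end{cases}\]
This modified product still satisfies
\begin{equation}\label{eq:ultra}
\langle x|z\rangle_p\geq\min\{\langle x|y\rangle_p,\langle y|z\rangle_p\}-\delta,
\end{equation}
since the inequality is trivial when two of $x,y,z$ coincide. For $p,x,y\in G$ and an integer $r\geq0$, define
\[\kappa_{p,r}(x,y)=\min\{\kappa(u^{-1}v):u,v\in G,\ \langle u|x\rangle_p\geq r,\ \langle v|y\rangle_p\geq r\}.\]
Informally, this is the complexity of the simplest pair that cannot be distinguished from $(x,y)$ by looking a distance $r$ from $p$. The choice $(u,v)=(x,y)$ is always allowed, so $\kappa_{p,r}(x,y)\leq\kappa(x^{-1}y)$.

\begin{proof}[Proof of Lemma \ref{lem:h2}]
Call $(p,r)\in G\times\Z_{\geq0}$ \emph{admissible} for $(x,y)$ if $r\geq(x|y)_p$, and define
\[h_2(x,y)=\sup\{q(p)-r+\kappa_{p,r}(x,y):(p,r)\text{ is admissible for }(x,y)\}.\]
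If $(p,r)$ is admissible, then $r\geq d(p,x)-d(x,y)$, so $q(p)-r\leq q(x)+d(x,y)$ by \eqref{eq:lip}. Hence $h_2(x,y)$ is finite. The function $h_2$ is symmetric because $\kappa(g^{-1})=\kappa(g)$. The admissible pair $(x,0)$ gives (H1). Since $\kappa_{gp,r}(gx,gy)=\kappa_{p,r}(x,y)$ and admissibility is invariant under left translation, (H2) holds with constant $D(q)$.

Next we prove the finiteness statement. Given $g\in G$, take $p=1$ and $r=\|g\|+1$. For all $u,v$ we have $(u|1)_1=0<r$ and $(v|g)_1\leq\|g\|<r$. So the only pair allowed in the definition of $\kappa_{1,r}(1,g)$ is $(1,g)$ itself, and
\[h_2(1,g)\geq\kappa(g)-\|g\|-1.\]
The set in the statement of the lemma therefore lies in the finite set $\{g:\kappa(g)\leq2C+1\}$.

It remains to prove (H3). We may assume that $y\neq x$ and $y\neq z$, as otherwise there is nothing to show. Let $(p,r)$ be admissible for $(x,z)$. It suffices to prove that
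\begin{equation}\label{eq:goal}
q(p)-r+\kappa_{p,r}(x,z)\leq\max\{h_2(x,y),h_2(y,z)\}+L+5\delta+1.
\end{equation}
There are two cases.

\begin{enumerate}[(1)]
\item \underline{One of $(x|y)_p$ and $(y|z)_p$ exceeds $r+\delta$.}

By symmetry, assume $(y|z)_p>r+\delta$. Since $(x|z)_p\leq r$, property (G1) gives $(x|y)_p\leq r+\delta$. Thus $(p,r+\delta)$ is admissible for $(x,y)$. Let $(u,v)$ realize $\kappa_{p,r+\delta}(x,y)$. Then $\langle u|x\rangle_p\geq r$, and $\langle v|z\rangle_p\geq r$ by \eqref{eq:ultra}. Hence $\kappa_{p,r}(x,z)\leq\kappa_{p,r+\delta}(x,y)$, and the left side of \eqref{eq:goal} is at most $h_2(x,y)+\delta$.

\item \underline{Both $(x|y)_p$ and $(y|z)_p$ are at most $r+\delta$.}

Put $r'=r+L+5\delta$. Then $(p,r')$ is admissible for both $(x,y)$ and $(y,z)$. Let $(u,v)$ realize $\kappa_{p,r'}(x,y)$, and let $(u',v')$ realize $\kappa_{p,r'}(y,z)$.

We claim that $(u,v)$ is linked to $(u',v')$. Assume that $v\neq u'$. Since $\langle v|y\rangle_p$ and $\langle u'|y\rangle_p$ are at least $r'$, inequality \eqref{eq:ultra} gives
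\[d(p,v)\geq(v|u')_p\geq r+L+4\delta.\]
Since $x\neq y$, two applications of \eqref{eq:ultra} give
\[\min\{\langle x|u\rangle_p,\langle u|v\rangle_p,\langle v|y\rangle_p\}\leq(x|y)_p+2\delta\leq r+3\delta.\]
The first and third entries are at least $r'>r+3\delta$, so $(u|v)_p\leq r+3\delta$. In the same way, $(u'|v')_p\leq r+3\delta$.

Let $m_1$ and $m_2$ be the vertices at distances $r+4\delta$ and $r+L+4\delta$ from $p$ on a geodesic from $p$ to $v$. Then $d(m_1,m_2)=L$. For $i=1,2$, we have $(v|m_i)_p=d(p,m_i)$, and (G1) yields
\[(u'|m_i)_p\geq d(p,m_i)-\delta\geq r+3\delta.\]
Lemma \ref{lem:basepoint}, applied with $(a,b)=(u,v)$ and with $(a,b)=(v',u')$, shows that $(u|v)_{m_i}\leq2\delta$ and $(u'|v')_{m_i}\leq2\delta$. This proves the claim.

As $\langle u|x\rangle_p\geq r$ and $\langle v'|z\rangle_p\geq r$, Lemma \ref{lem:kappa} now gives
\[\kappa_{p,r}(x,z)\leq\kappa(u^{-1}v')\leq\max\{\kappa_{p,r'}(x,y),\kappa_{p,r'}(y,z)\}+1.\]
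Adding $q(p)-r=q(p)-r'+L+5\delta$ to both sides proves \eqref{eq:goal}.\qedhere
\end{enumerate}
\end{proof}

\section{Products and extensions}\label{sec:extensions}

By Lemma \ref{lem:upper}, the conclusion that only hyperbolic groups have largest actions holds for every group with a proper family. We record three further sources of proper families.

\subsection{Subdirect products}

\begin{prop}\label{prop:subdirect}
Let $G_1,\ldots,G_k$ be countable groups, each acylindrically hyperbolic or virtually cyclic. If $G\leq G_1\times\cdots\times G_k$ surjects onto every factor, then $G$ has a proper family.
\end{prop}

\begin{proof}
Each $G_i$ has a proper family, either by Theorem \ref{thm:proper} or because it is hyperbolic. Pull all of these actions back to $G$; they remain cobounded. A subset of $G$ which is bounded in all of them has finite image in every $G_i$, so it is finite.
\end{proof}

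\subsection{Generalized Baumslag--Solitar groups}

A \emph{generalized Baumslag--Solitar group} is the fundamental group of a finite graph of groups whose vertex and edge groups are infinite cyclic. The actions below are the standard ones, and are used for $BS(m,n)$ in \cite[Section~3.2]{ar}.

\begin{prop}\label{prop:gbs}
Every generalized Baumslag--Solitar group $G$ has a proper family.
\end{prop}

\begin{proof}
Choose a maximal subtree of the underlying graph. Then $G$ has a generator $a_v$ for each vertex and a generator $t_e$ for each edge outside the subtree. Edges of the subtree give relations $a_v^m=a_w^n$, and the other edges give relations $t_ea_v^mt_e^{-1}=a_w^n$, where the nonzero integers $m,n$ depend on the edge. Choose nonzero real numbers $c_v$ with $mc_v=nc_w$ for each edge of the subtree. We obtain an affine action on $\R$ by letting $a_v$ translate by $c_v$ and letting $t_e$ multiply by $nc_w/(mc_v)$.

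If all the multipliers are $\pm1$, this is a cobounded isometric action on $Y=\R$. Otherwise it extends to a cobounded action on $Y=\hyp^2$. The action on the Bass--Serre tree is also cobounded. Since this tree is locally finite, a subset of $G$ which is bounded in it lies in finitely many cosets $g\langle a_v\rangle$ of a fixed vertex group. A subset of such a coset is bounded in $Y$ only if it is finite. So the two actions form a proper family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
Groups of the first five kinds are countable, and are acylindrically hyperbolic or virtually cyclic; see \cite[Theorem~1.1 and Section~8]{osin} and \cite[Corollary~2.6]{mo}. For these groups, apply Theorem \ref{thm:main}. For the last two kinds, combine Lemma \ref{lem:upper} with Propositions \ref{prop:subdirect} and \ref{prop:gbs}.

A right-angled Artin group is a direct product of cyclic and acylindrically hyperbolic groups \cite[Corollary~2.13]{mo}. The braid group on $n\geq3$ strands is a subdirect product of its abelianization $\Z$ and its quotient by the center. This quotient has finite index in the mapping class group of the sphere with $n+1$ punctures, so it is acylindrically hyperbolic.
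\end{proof}

\subsection{Extensions with cyclic kernel}

The next statement will be applied to Seifert manifolds. For central extensions the argument is known; compare \cite{anr,tw}.

\begin{prop}\label{prop:cyclic}
Let $\langle z\rangle$ be an infinite cyclic normal subgroup of $G$ such that $Q=G/\langle z\rangle$ is hyperbolic. Then $G$ has a proper family.
\end{prop}

\begin{proof}
A subset of $G$ whose image is bounded in a locally finite Cayley graph of $Q$ lies in finitely many cosets of $\langle z\rangle$. So it is enough to find a hyperbolic structure on $G$ in which $z$ is loxodromic.

The centralizer $G_0$ of $z$ has index at most two in $G$, and is a central extension of a hyperbolic group by $\Z$. Neumann and Reeves \cite{nr} proved that every such extension is defined by a bounded cocycle. The corresponding $\Z$--coordinate is a quasimorphism on $G_0$, and its homogenization $\varphi$ satisfies $\varphi(z)=1$. If $G=G_0$, we use $\LL_\varphi$.

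Otherwise choose $r\in G\setminus G_0$, so that $rzr^{-1}=z^{-1}$, and put $\psi(g)=\varphi(g)-\varphi(rgr^{-1})$ for $g\in G_0$. Then $\psi(z)=2$ and $\psi(rgr^{-1})=-\psi(g)$. The generating set $S=\{g\in G_0:|\psi(g)|<C\}$ which defines $\LL_\psi$ is therefore invariant under conjugation by $r$. Hence a word of length $n$ in $S\cup\{r^{\pm1}\}$ representing an element of $G_0$ can be rewritten as $s_1\cdots s_kr^{2j}$ with $s_i\in S$ and $k+2|j|\leq n$. It follows that the inclusion $\Gamma(G_0,S)\to\Gamma(G,S\cup\{r\})$ is a quasi-isometry. Thus $[S\cup\{r\}]$ is a lineal structure on $G$ in which $z$ is loxodromic.
\end{proof}

\section{Fundamental groups of 3--manifolds}\label{sec:3mfld}

In this section we prove Theorem \ref{thm:3mfld}. We use geometrization and standard facts about Seifert and Sol manifolds, for which we refer to \cite{scott} and \cite[Chapter~1]{afw}. In particular, a closed orientable Sol manifold is either a torus bundle with Anosov monodromy, or is double covered by such a bundle and has $b_1=0$.

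The exceptional cases of the theorem come from the following lemma.

\begin{lem}\label{lem:amenable}
Let $G$ be a finitely generated amenable group with no quasi-parabolic structure. Let $N$ be a finite-index normal subgroup of $G$ which has the same first Betti number as each of its finite-index subgroups. If at most one line in $\Hom(N,\R)$ is invariant under conjugation by $G$, then $\HH(G)$ has at most two elements. In particular, it has a largest element.
\end{lem}

\begin{proof}
Since $G$ is amenable, it has no structure of general type. So we must show that it has at most one lineal structure.

Given a lineal structure, let $G_0$ be the subgroup of index at most two which fixes both boundary points. Its Busemann quasimorphism $\beta$ is a nonzero homomorphism, and conjugation by any element of $G$ sends $\beta$ to $\pm\beta$. By the assumption on Betti numbers, the restriction map $\Hom(N,\R)\to\Hom(N\cap G_0,\R)$ is a $G$--equivariant isomorphism. Hence $\beta$ determines an invariant line in $\Hom(N,\R)$.

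Any two lineal structures determine the same line, so their Busemann homomorphisms are proportional on some finite-index subgroup. The two structures then have the same bounded subsets in that subgroup, and hence in $G$. Therefore they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3mfld}]
Write $G=\pi_1(M)$. We first show that each of the three conditions gives a largest element. This is clear for (1).

In case (2), $G$ is a central extension by $\Z$ of a Euclidean orbifold group containing a rotation of order at least three. Let $\Lambda\cong\Z^2$ be the group of translations in the orbifold group, and let $N$ be its preimage in $G$. Then $N$ is finitely generated and nilpotent, so it has the same first Betti number as its finite-index subgroups. The group $G$ has polynomial growth, so it has no quasi-parabolic structure. The space $\Hom(N,\R)$ has dimension at most three. It contains the invariant plane $\Hom(\Lambda,\R)$, and the rotation preserves no line in this plane. Two distinct invariant lines would span a second invariant plane, which would meet the first in an invariant line. So there is at most one invariant line, and Lemma \ref{lem:amenable} applies.

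In case (3), $G$ is solvable and has no nonzero homomorphism to $\R$. It therefore has no nonzero Busemann quasimorphism, and so no quasi-parabolic structure. Let $N$ be the fundamental group of an Anosov torus bundle double covering $M$. Every finite cover of this bundle is again an Anosov torus bundle, and so has $b_1=1$. Lemma \ref{lem:amenable} applies again.

Conversely, suppose that $\HH(G)$ has a largest element and that $G$ is not hyperbolic. By Lemma \ref{lem:upper}, $G$ has no proper family, and by Theorem \ref{thm:main} it is not acylindrically hyperbolic. If $M$ were reducible, then $G$ would be $\Z$ or a nontrivial free product, and hence virtually cyclic or acylindrically hyperbolic. So $M$ is irreducible.

Minasyan and Osin \cite[Corollary~2.9]{mo} proved that if a compact, orientable, irreducible 3--manifold has a fundamental group which is not acylindrically hyperbolic, then the manifold is Seifert fibered or the group is virtually polycyclic. In the second case $M$ is Seifert fibered or is a closed Sol manifold \cite[Section~1.11]{afw}. We consider these two possibilities in turn.

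Suppose that $M$ is Seifert fibered, with base orbifold $B$ and orbifold group $Q$. The group $Q$ is infinite, since otherwise $G$ would be virtually cyclic. So the kernel of $G\to Q$ is infinite cyclic, and Proposition \ref{prop:cyclic} shows that $Q$ is not hyperbolic. Thus $B$ is a closed Euclidean orbifold, and $G$ is virtually nilpotent. As $M$ is orientable, all singular points of $B$ are cone points. Hence either (2) holds, or $B$ is the torus, the Klein bottle, $S^2(2,2,2,2)$, or $\R P^2(2,2)$.

In the last four cases, the linear parts of all elements of $Q$ are diagonal in suitable orthonormal coordinates on $\R^2$. So $Q$ acts coboundedly on each coordinate line. These two lineal structures are distinct, because they form a proper family for the non-hyperbolic group $Q$. They pull back to distinct lineal structures on $G$. Every structure on the virtually nilpotent group $G$ is elliptic or lineal, so these two have no common upper bound. This is a contradiction, and so (2) holds.

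Finally, suppose that $M$ is a closed Sol manifold and that (3) fails. Then $G=\Z^2\rtimes_\phi\Z$, where $\phi$ has real eigenvalues $\lambda_1,\lambda_2$ with $|\lambda_1|>1>|\lambda_2|$. Choose nonzero linear functionals $\ell_i$ on $\R^2$ with $\ell_i\circ\phi=\lambda_i\ell_i$. As in \cite[Section~7]{ar}, sending $(v,n)$ to the affine map $x\mapsto\lambda_i^nx+\ell_i(v)$ gives a cobounded action on $\hyp^2$ for $i=1,2$. If a subset of $G$ is bounded in both actions, then $n$, $\ell_1(v)$, and $\ell_2(v)$ are bounded on it, so it is finite. Thus $G$ has a proper family, which is again a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

The three subsections below prove the three parts of Theorem \ref{thm:sharp}. Each uses the following observation. If $G$ is an HNN extension of $A$ with stable letter $t$, then the action on the Bass--Serre tree represents the structure $[A\cup\{t\}]$. This structure dominates every structure in which $A$ is bounded.

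\subsection{An uncountable group}

Let $A=\Sym(\N)$ and $G=A*\langle t\rangle$. The action of $G$ on the Bass--Serre tree is acylindrical and of general type. The group $G$ is uncountable, so it is not hyperbolic. By a theorem of Bergman \cite{bergman} (see also \cite{cornulier}), every isometric action of $A$ on a metric space has bounded orbits. Hence $[A\cup\{t\}]$ is the largest element of $\HH(G)$.

\subsection{A group with a WWPD element}

A loxodromic element of a group acting on $X$ is \emph{WWPD} if the orbit of its pair of fixed points is discrete in the space of pairs of distinct points of $\partial X$. This weakening of WPD is the source of many of the quasimorphisms in \cite{ar,anr}.

Let $A$ be Thompson's group of homeomorphisms of the circle, and let $\Omega$ be the set of dyadic points. The group $A$ is finitely presented, is transitive on $\Omega$, and has finitely many orbits on $\Omega^k$ for every $k$. The stabilizer of a point $\omega\in\Omega$ is Thompson's group of homeomorphisms of the interval, which is finitely generated and contains $\Z^2$. See \cite{cfp}. Moreover, no action of $A$ on a hyperbolic space has a loxodromic element \cite{bfg}.

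Let $N$ be the free group with basis $\Omega$, and let $G=N\rtimes A$. This is the HNN extension of $A$ whose stable letter $\omega$ commutes with the stabilizer of $\omega$ in $A$. So $G$ is finitely presented and is not hyperbolic. The Bass--Serre tree is the Cayley tree of $N$, and the action of $G$ on it is faithful and of general type. Distinct translates of the axis of $\omega$ share at most one vertex, so $\omega$ is WWPD.

To see that this action is largest, we show that $A$ is bounded in every $[S]\in\HH(G)$. We may assume that $[S]$ is not elliptic, so that $G$ has a loxodromic element.

We claim that $N$ contains a loxodromic element. Otherwise the action of $N$ is elliptic or parabolic. Suppose it is elliptic. For $f\in N$ and $a\in A$ we have $(fa)^k\in Na^k$, so $\|(fa)^k\|_S-\|a^k\|_S$ is bounded, and $fa$ is not loxodromic. Suppose instead that it is parabolic. Then $G$ fixes the unique fixed point of the normal subgroup $N$. The Busemann quasimorphism vanishes on $N$ and on $A$, so it is bounded on $G=NA$, and therefore it is zero. In both cases $G$ has no loxodromic element, which proves the claim.

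Let $f\in N$ be loxodromic, and let $C\leq A$ be the pointwise stabilizer of the finitely many letters which occur in $f$. The group $C$ commutes with $f$, so it fixes two boundary points. It has no loxodromic elements, so it is bounded in $[S]$. Since $A$ has finitely many orbits on each $\Omega^k$, it has finitely many orbits on $A/C\times A/C$. Thus $A$ is a finite union of double cosets $CaC$, and so $A$ is bounded.

\subsection{The Baumslag--Gersten group}

Let
\[G=\langle a,b,t: bab^{-1}=a^2,\ tat^{-1}=b\rangle.\]
This is an HNN extension of $A=\langle a,b\rangle\cong BS(1,2)$, so it is not hyperbolic. The associated subgroups $\langle a\rangle$ and $\langle b\rangle=t\langle a\rangle t^{-1}$ are proper subgroups of $A$ with trivial intersection. Hence $G$ is acylindrically hyperbolic by \cite[Corollary~2.3]{mo}.

Let $[S]\in\HH(G)$. The element $a$ is conjugate to its square, so it is not loxodromic. Suppose that it is parabolic, with fixed point $\xi$. As in \cite[Section~3.2]{ar}, the first relation shows that $b\xi=\xi$. By the second relation, $b$ is parabolic with unique fixed point $t\xi$, so $t\xi=\xi$ as well. Thus $G$ fixes $\xi$. The structure is not lineal, since $a^2$ fixes only one boundary point, and so it is quasi-parabolic.

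If $[S]$ is not quasi-parabolic, it follows that $a$ and its conjugate $b$ are elliptic. Every element of $A$ has the form $b^{-i}a^jb^k$, so $A$ is bounded in $[S]$. Hence $[A\cup\{t\}]$ dominates every structure which is not quasi-parabolic. For this group, therefore, Theorem \ref{thm:main} cannot be proved by exhibiting only lineal and general type actions.

\end{document}
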